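\documentclass[letterpaper,12pt,reqno]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newtheorem{thmintro}{Theorem}
\renewcommand{\thethmintro}{\Alph{thmintro}}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem*{remark*}{Remark}

\newcommand{\eps}{\varepsilon}
\newcommand{\RR}{\mathbb R}
\newcommand{\NN}{\mathbb N}
\newcommand{\LL}{\mathcal L}
\newcommand{\MM}{\mathcal M}
\newcommand{\KK}{\mathcal K}
\newcommand{\BB}{\mathcal B}

\title{Superquadratic orbit growth for billiards in polygons}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Consider the billiard in a Euclidean polygon. Katok conjectured that the number of generalized diagonals of length at most $T$ is $O(T^{2+\eps})$. We disprove this conjecture. For every $d$ we construct a simple polygon with at least $T^d$ generalized diagonals, and at least $T^d$ families of periodic trajectories, of length at most $T$ for all large $T$. Moreover, its complexity function eventually exceeds $n^d$. We assemble orbits from saddle connections with prescribed transition times. We use this to build a network of saddle connections which contains many rescaled copies of itself.
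\end{abstract}

\maketitle

\section{Introduction}

We study how many orbits of a given length the billiard in a polygon $\Omega$ can have. A \emph{generalized diagonal} is a trajectory which starts and ends at a vertex and meets no vertex in between. Let $N_\Omega(T)$ count those of length at most $T$. Let $P_\Omega(T)$ count the parallel families of periodic trajectories of length at most $T$. The \emph{complexity} $p_\Omega(n)$ is the number of sequences of $n$ sides which some trajectory hits consecutively.

When the angles of $\Omega$ are rational multiples of $\pi$, Masur \cite{Ma88,Ma90} showed that $N_\Omega$ and $P_\Omega$ grow quadratically. For convex rational polygons it follows that the complexity is cubic \cite{CHT}. For an arbitrary simple polygon, Katok \cite{Ka87} proved that the growth is subexponential. He later included the growth problem in his list of the five most resistant problems in dynamics \cite[Problem 3]{Ka5}, and conjectured that
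\[ N_\Omega(T)=O(T^{2+\eps})\quad\text{for every polygon $\Omega$ and every $\eps>0$;} \]
see also \cite[Conjecture 1]{Sc}. Gutkin's survey \cite[Section 4]{Gu} records the weaker conjecture that $P_\Omega$ has a universal polynomial upper bound.

In the direction of these conjectures, Scheglov \cite{Sc} proved a bound of the form $\exp(T^\eps)$ for almost every triangle. Krueger, Nogueira, and Troubetzkoy \cite{KNT} showed that a Baire generic polygon has nearly the rational growth rate along a subsequence. The lower bounds for irrational polygons in \cite{Tr,Ho} are below the rational rate, and we know of no earlier example which exceeds it.

We prove the following.

\begin{thmintro}\label{thm:A}
For every $d$ there is a simple polygon $\Omega$ such that
\[ N_\Omega(T)\geq T^d,\qquad P_\Omega(T)\geq T^d,\qquad p_\Omega(n)\geq n^d \]
for all sufficiently large $T$ and $n$. The first two bounds also hold when length is measured by the number of reflections.
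\end{thmintro}

Thus Katok's conjecture is false, and no exponent works for all polygons in any of the three counting problems. The same happens on the nonpositively curved flat surfaces studied in \cite{CCESW}.

\begin{thmintro}\label{thm:B}
For every $d$ there is a compact flat surface of genus at least $2$, with finitely many cone points, all of angle greater than $2\pi$, which has at least $T^d$ saddle connections and at least $T^d$ maximal flat cylinders of length at most $T$, for all sufficiently large $T$.
\end{thmintro}

\begin{remark*}
Our polygons are not convex, and their number of sides is very large and depends on $d$. Theorem~\ref{thm:A} says nothing about triangles or about almost every polygon. It is compatible with a polynomial upper bound whose exponent depends on the polygon.
\end{remark*}

\subsection{Outline of the argument}

Our construction has some resemblance to the way Call, Constantine, Erchenko, Sawyer, and Work produce orbits on a flat surface \cite[Sections 4, 5 and 7]{CCESW}. Geodesics branch at cone points, so they can be assembled from saddle connections. Those authors join given segments by saddle connection paths, enforce a common transition time by winding around two closed geodesics, and obtain growth from the freedom in making the choices.

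The resulting geodesics pass through cone points, so they are not billiard trajectories. We work with the paths which turn by exactly $\pm\pi$, which belong to the singular set of \cite{CCESW}. We then tilt the saddle connections slightly, so that many of these paths are shadowed by straight lines. To first order, a tilted network is described by a piecewise affine system which we call a \emph{circuit}. The triangle map of Casati and Prosen \cite{CP} is a small-angle model of the same kind. A \emph{copy} of one circuit in another replaces each saddle connection by one which is $L$ times as long. There are four steps.

\begin{itemize}
\item[(I)] Every large circuit has $M$ copies in a circuit which is larger only by a constant factor, where $M$ is an arbitrarily high power of $L$. This is the source of the fast growth.
\item[(II)] A single fixed network contains a copy of every member of a computable family of circuits. The cost in length is exponential in the memory used by the computation.
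\item[(III)] Applying (I) many times and (II) once gives a circuit with many rescaled copies of itself.
\item[(IV)] This circuit is a common fixed point of a family of renormalization maps. A point on a stable manifold of one of them gives the polygon.
\end{itemize}

We borrow several ideas from the theory of computation. Mirrors were used to simulate machines in \cite{RTY}. Step (II) uses Minsky's counter programs \cite{Mi}, the traversal of a configuration tree from \cite{Si,LMT}, and Bennett's method of undoing a computation \cite{Be}. Step (III) is modeled on the self-simulating automata and tilings of \cite{Ga,DRS}.

\subsection{Organization of the paper}

Circuits and their copies are defined in Section~\ref{sec:background}. Steps (I), (II), and (III) occupy Sections~\ref{sec:copies}, \ref{sec:universal}, and \ref{sec:self}. In Section~\ref{sec:polygon} we pass from circuits to polygons, and in Section~\ref{sec:count} we prove Theorems~\ref{thm:A} and \ref{thm:B}.

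\section{Background}\label{sec:background}

\subsection{Setting and definitions}

\begin{definition}
A \emph{circuit} consists of finitely many nodes and wires. Each node is a \emph{switch} or a \emph{joint}, and has two in-ports and two out-ports, each pair numbered $1,2$. A wire runs from an out-port to an in-port, and no port lies on two wires. A port on no wire is \emph{free}, and a circuit without free ports is \emph{closed}. Each port carries a real number, its \emph{kick}, which is zero if the port is free. We write $\lambda C$ for the circuit $C$ with all kicks multiplied by $\lambda>0$.
\end{definition}

A \emph{state} is a pair $(y,s)\in\RR^2$, thought of as the position and slope of a nearly horizontal line. A wire with kick $a$ at its start and kick $b$ at its end acts by
\begin{equation}\label{eq:wire}
(y,s)\longmapsto (y+s+a,\ s+a+b).
\end{equation}
This is the \emph{free flight} $(y,s)\mapsto(y+s,s)$ followed by a translation. Every translation can be obtained, and integer translations come from integer kicks.

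Nodes do not change the state. A joint sends in-port $i$ to out-port $i$. A switch sends in-port $i$ to out-port $i$ if $y>0$, and to out-port $3-i$ if $y<0$. A switch therefore behaves like a cone point of angle $4\pi$.

A \emph{ray} of length $n$ is a sequence of $n$ consecutive wires, called its \emph{path}, with states at the $n+1$ nodes visited, obeying these rules. We require $y\neq0$ at the intermediate switches, but not at the two ends. The \emph{height} of a ray is the maximum of $|y|$ over its states. Its \emph{clearance} is the minimum of $|y|$ at its intermediate switches, or $\infty$ if there are none.

We will use two consequences of \eqref{eq:wire}. First, along a fixed path the difference of two solutions moves by free flight. In particular, a path carries at most one ray with $y=0$ at both ends. Second, the final state depends on the kicks only through their sum and their first moment in time.

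\begin{definition}\label{def:copy}
A \emph{copy} of $C$ in $D$ with \emph{delay} $L$ assigns to each node $v$ of $C$ a node $\varphi(v)$ of $D$ of the same kind, and a number $\sigma_v$. To each wire from out-port $o$ of $v$ to in-port $i$ of $v'$, with kicks $a,b$, it assigns a ray of length $L$ in $D$. This ray must leave out-port $o$ of $\varphi(v)$ with state $(0,\sigma_v-a)$ and reach in-port $i$ of $\varphi(v')$ with state $(0,\sigma_{v'}+b)$.

An \emph{embedding} of \emph{multiplicity} $M$ is a family of $M$ copies with the same delay, all of whose rays are distinct. Its height and clearance are the largest height and the smallest clearance of these rays. The multiplicity is $1$ unless stated otherwise.
\end{definition}

\subsection{Basic results}

\begin{lemma}\label{lem:lift}
Suppose $D$ embeds in $E$ with delay $L$, multiplicity $M$, height $H$, and clearance $m$.
\begin{itemize}
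\item[(a)] Each copy takes a ray of $D$ of height $Y<m/L$ to a ray of $E$ of height at most $H+LY$, its \emph{lift}. The state $(y,s)$ at $v$ becomes $(Ly,\sigma_v+s)$ at $\varphi(v)$.
\item[(b)] If $C$ embeds in $D$ with data $L',M',H',m'$ and $LH'\leq m/2$, then $C$ embeds in $E$ with delay $LL'$, multiplicity $MM'$, height at most $H+LH'$, and clearance at least $\min\{m/2,m'\}$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose a wire of $D$ with kicks $a,b$ takes $(y,s)$ to $(y',s')$. Follow the path assigned to it, starting from $(Ly,\sigma_v+s)$. After $t$ steps the difference from the assigned ray is $(Ly+t(s+a),\,s+a)$. Its first coordinate moves linearly from $Ly$ to $Ly'$, so it is at most $LY<m$ in absolute value. Hence the signs at the intermediate switches are unchanged, and the final state is $(Ly',\sigma_{v'}+s')$. At $\varphi(v')$ the sign of the position is the same as at $v'$, so these pieces fit together. This proves (a).

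For (b), lift the rays of the first embedding. The bounds follow from the same calculation. Cutting a lifted path into blocks of length $L$ recovers both the copy used and the original path, so the lifted rays are distinct.
\end{proof}

\begin{lemma}\label{lem:tree}
Let $M=2^\mu$, let $0<t_1\leq t_2\leq 2t_1$ be rational, and let $w_1,\dots,w_M\in\mathbb Q^2$. There are two circuits with rational kicks, each a tree with $2M$ nodes whose root and $M$ leaves are joints, such that for $1\leq u\leq M$ and $t\in[t_1,t_2]$ the following hold.
\begin{itemize}
\item[(a)] In the \emph{splitting tree}, the state $3^u(t,1)$ at the root starts a ray of length $\mu+1$ to the $u$th leaf.
\item[(b)] In the \emph{merging tree}, the state $3^u(-t,1)$ at the root ends a ray of length $\mu+1$ from the $u$th leaf.
\end{itemize}
In both cases the $u$th path acts by free flight followed by translation by $w_u$.
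\end{lemma}

\begin{proof}
Place a complete binary tree of $M-1$ switches between the root and the leaves. After $j$ steps of free flight, the positions belonging to $u$ fill the interval $3^u[t_1+j,t_2+j]$. These intervals are disjoint and increase with $u$. At each switch we may therefore choose a rational threshold separating the two halves of the set of indices which reach it. Subtract the threshold from $y$ on the incoming wire and add it back on both outgoing wires. Put the extra translation $w_u$ on the wire to the $u$th leaf. Part (b) is the same construction with time reversed.
\end{proof}

Identify the leaves of a splitting tree with those of a merging tree, and let the total translation on the $u$th path be $(-3^u(t_1+t_2+2\mu+2),0)$. We call the result the \emph{lens} for $[t_1,t_2]$. It has $3M$ nodes and fewer than $4M$ wires, and in $2\mu+2$ steps it performs
\begin{equation}\label{eq:lens}
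3^u(t,1)\longmapsto 3^u(t-t_1-t_2,\,1)\qquad(1\leq u\leq M,\ t_1\leq t\leq t_2).
\end{equation}
In other words, it makes $M$ lines which diverge from a point converge again.

\section{Every circuit has many copies in a circuit of comparable size}\label{sec:copies}

The goal of this section is Proposition~\ref{prop:copies}. The $M$ copies will share their nodes and differ in their slopes. Each wire then needs a lens, and a lens has about $M$ nodes. We reduce this cost in two ways: one lens serves $K$ wires, and the lenses are themselves replaced by copies.

Fix powers of two $K\geq8$ and $M=2^\mu$.

\begin{definition}
A \emph{bank} with $n$ channels and delay $\Lambda$ is a circuit with rational kicks which has, for each channel, an entrance joint with free in-ports and an exit joint with free out-ports. For $1\leq u\leq M$ and $t\in[6K,12K]$, the state $3^u(t,1)$ at out-port $1$ of an entrance must start a ray of length $\Lambda$ which reaches in-port $1$ of the corresponding exit with state $3^u(t-18K,1)$.
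\end{definition}

For example, $n$ disjoint lenses for $[6K,12K]$ form a bank. Given a bank $\BB$ with $n$ channels, a circuit $C$ with at most $nK$ wires, and $\rho>0$, we build a circuit $S(C,\BB,\rho)$ out of blocks and routes.

\smallskip
\noindent\textbf{Blocks.}
For each node $v$ of $C$ take a node of the same kind, the \emph{center}, and four switches, the \emph{gates}. Wire out-port $1$ of the $i$th input gate to in-port $i$ of the center. Wire out-port $i$ of the center to in-port $1$ of the $i$th output gate. These wires have zero kicks.

A ray which enters in-port $1$ of input gate $o$ and keeps $y>0$ leaves by out-port $1$ of output gate $o$. We call this the \emph{upper lane} of out-port $o$ of $v$. A ray which enters in-port $2$ of input gate $i$ and keeps $y<0$ leaves by out-port $2$ of an output gate, namely gate $3-i$ if $v$ is a switch and gate $i$ if it is a joint. We call this the \emph{lower lane} of in-port $i$.

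Extend each of the four lanes by a wire and a joint at both ends. A lane now has length $4$, and the block has $13$ nodes. The new wires get the following kicks:
\[
\begin{array}{l|cc}
 &\text{first wire}&\text{last wire}\\ \hline
\text{upper lane of an out-port with kick }a&(a,-2a)&(2a,-a)\\
\text{lower lane of an in-port with kick }b&(-b,2b)&(-2b,b)
\end{array}
\]
Over a whole lane these kicks cancel. In between they displace $y$ by at most $|a|$ or $|b|$.

\smallskip
\noindent\textbf{Routes.}
Divide the wires of $C$ into at most $n$ \emph{bundles} of at most $K$ wires, and give each bundle a channel of $\rho\BB$. For a bundle $e_1,e_2,\dots$, connect in series the upper lanes of the initial ports of $e_1,e_2,\dots$, then the channel, and then the lower lanes of the final ports of $e_1,e_2,\dots$. Use chains of joints with zero kicks. Choose their lengths so that the center of the $j$th upper lane is $12K-6j$ steps before the entrance, and the center of the $j$th lower lane is $6K+6j$ steps after the exit. Add a joint at each end of the route. This takes $O(K)$ joints per bundle.

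\begin{lemma}\label{lem:wall}
There are $m_0,B_0>0$, depending only on $\BB$, $K$, and $M$, with the following property. If all kicks of $C$ lie in $[-\rho,\rho]$, then $C$ embeds in $S(C,\BB,\rho)$ with multiplicity $M$, delay $\Lambda+18K$, clearance at least $m_0\rho$, and height at most $B_0\rho$. In the $u$th copy, $\varphi(v)$ is the center of the block of $v$, and $\sigma_v=3^u\rho$.
\end{lemma}

\begin{proof}
Let $e_j$ have kicks $a,b$, and put $\sigma=3^u\rho$. Start at the center of its upper lane with state $(0,\sigma-a)$. At the end of the lane the state is $\sigma(2,1)$. The position stays at least $\sigma-\rho>0$, so the ray follows the remaining upper lanes and enters the channel with state $\sigma(12K-6j,1)$.

It leaves the channel with state $\sigma(-6K-6j,1)$. The position then stays at most $\rho-\sigma<0$ until the center of the $j$th lower lane. The ray enters that lane with state $\sigma(-2,1)$ and reaches its center with state $(0,\sigma+b)$, as required.

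The rays through $\BB$ form a compact family, which gives $m_0$ and $B_0$. The initial port and slope determine $e_j$ and $u$, so all the rays are distinct.
\end{proof}

\begin{lemma}\label{lem:bank}
Let $\BB$ be a bank with $n$ channels and delay $\Lambda$, where $M$ divides $n$. Then there is a bank with $nK/4$ channels and delay
\[ (2\mu+2)(\Lambda+18K)+2(\mu+4), \]
whose number of nodes exceeds that of $\BB$ by $O(nK)$. The implied constant is absolute.
\end{lemma}

\begin{proof}
Put $L=\Lambda+18K$ and $\tau=\mu+4$. Let $C$ consist of $nK/(4M)$ disjoint lenses for the interval $[(6K+\tau)/L,\,(12K+\tau)/L]$. It has fewer than $nK$ wires, so we can form $S(C,\BB,\rho)$ for a large integer $\rho$.

For each lens, the lower lane of in-port $1$ of its first node belongs to no route. Wire the root of a merging tree to the start of this lane. Use Lemma~\ref{lem:tree} with $t_1=t_2=3$, scaled by $\rho$, and choose the translations so that the state $(0,0)$ at the $u$th leaf reaches the center as $(0,3^u\rho)$. This takes $\tau$ steps. Similarly, attach a splitting tree to the upper lane of out-port $1$ of the last node of the lens, so that $(0,3^u\rho)$ at the center reaches the $u$th leaf as $(0,0)$ after $\tau$ steps. These two leaves will be the entrance and exit of a channel. There are $M$ channels per lens, hence $nK/4$ in all.

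Consider a state $3^w(t,1)$ at such an entrance, with $1\leq w\leq M$ and $t\in[6K,12K]$. The clearances in the two trees, in the lanes, and in Lemma~\ref{lem:wall} are bounded below by a multiple of $\rho$. For large $\rho$ the ray therefore reaches the center with state $(3^w(t+\tau),\,3^u\rho+3^w)$. In the $u$th copy this is the lift of $3^w((t+\tau)/L,1)$, which the lens takes to $3^w((t-18K-\tau)/L,1)$. By Lemma~\ref{lem:lift}(a), our ray reaches the last center with state $(3^w(t-18K-\tau),\,3^u\rho+3^w)$. It arrives at the exit with state $3^w(t-18K,1)$.

The blocks, routes, and trees contribute $O(nK)$ nodes.
\end{proof}

\begin{proposition}\label{prop:copies}
There is an absolute constant $c_0$, a power of two, with the following property. For every $d\in\NN$ there are integers $L\geq2$, $M\geq L^d$, $B\geq1$, a power of two $W$, and a construction which assigns to each $\rho>0$ and each closed circuit $C$ with nodes $0,\dots,n-1$, where $W\mid n$, a closed circuit $S_\rho(C)$ with nodes $0,\dots,c_0n-1$, such that the following hold.
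\begin{itemize}
\item[(a)] If all kicks of $C$ lie in $[-\rho,\rho]$, then $C$ embeds in $S_\rho(C)$ with delay $L$, multiplicity $M$, clearance at least $\rho$, and height at most $B\rho$. All kicks of $S_\rho(C)$ then lie in $[-B\rho,B\rho]$.
\item[(b)] The construction is described by a finite table, independent of $C$ and $\rho$, which reads a port and the last $\log_2(c_0W)$ binary digits of its node $c_0v+\alpha$, where $0\leq\alpha<c_0$.
\begin{itemize}
\item The table gives the kind of the node, or says that it is the kind of $v$.
\item It gives the kick as an integer multiple of $\rho$, or as $0$, $\pm1$, or $\pm2$ times the kick at a port of $v$.
\item The other end of the wire is found by rewriting these digits at most twice. In between, one asks at most once for the other end of a wire of $C$, and only one further bit has to be remembered during this query.
\end{itemize}
\end{itemize}
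\end{proposition}

\begin{proof}
Take $M=(K/4)^{3d}$. Start with a bank of $M$ lenses, which has $3M^2$ nodes, and apply Lemma~\ref{lem:bank} $3d$ times. The number of channels grows geometrically. We obtain a bank $\BB$ with $M^2$ channels and $O(M^2)$ nodes, with an absolute implied constant. Its delay satisfies
\[ L:=\Lambda+18K=O_d\bigl(K(\log K)^{3d+1}\bigr). \]
Fix $K$ so large that $L\leq(K/4)^3$. Then $M\geq L^d$. Choose an integer $\kappa\geq1/m_0$ such that $\kappa\BB$ has integer kicks.

Let $W=M^2K/2$ and divide the nodes of $C$ into groups of $W$ consecutive nodes. The $M^2K$ wires which start in a group are bundled in their natural order and served by their own bank $\kappa\rho\BB$. This is the construction above for a disjoint union of banks, so Lemma~\ref{lem:wall} gives (a).

Let $X$ denote one bank together with the joints of its routes. It does not depend on $C$, and it has $O(W)$ nodes. Use the numbers $c_0v+\alpha$ with $\alpha<13$ for the block of $v$. Use the remaining numbers over a group for its $X$, padded with idle joints. This is possible for an absolute $c_0$. Each block and each $X$ has equally many free in-ports and out-ports, and we close it up by a fixed matching with zero kicks.

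Every wire now lies in a block, lies in some $X$, or joins an end of a lane to some $X$. An upper lane is joined to the $X$ of its own group. A lower lane is joined to the $X$ of the group in which the corresponding wire of $C$ starts. Only this last case needs a query to $C$, and the extra bit records which end of the lane is concerned. This proves (b).
\end{proof}

\section{One network contains every circuit in a computable family}\label{sec:universal}

We first allow circuits to have memory, and then show that the memory can be stored in the slope.

\begin{definition}
In a \emph{circuit with $k$ counters}, a state also includes a vector $x\in\mathbb Z_{\geq0}^k$, to which each wire adds a fixed element of $\{0,\pm1\}^k$. There is a third kind of node, a \emph{test} of the $j$th counter. It sends in-port $i$ to out-port $i$ if $x_j>0$, and to out-port $3-i$ if $x_j=0$. A copy of an ordinary circuit in such a circuit also assigns a counter vector to each node, and its rays begin and end with these vectors.
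\end{definition}

In the next lemma the ray winds around two loops, and the two winding numbers compensate each other so that the transition time is constant. Compare \cite[Section 5]{CCESW}.

\begin{lemma}\label{lem:counter}
Let $D$ be a circuit with $k\geq1$ counters, let $R\geq1$ be an integer, let $\rho>0$, and put $L=12R+2$. There is a circuit $D'$ with $k-1$ counters such that the following hold.
\begin{itemize}
\item[(a)] The nodes and wires of $D'$ do not depend on $R$, $\rho$, or the kicks of $D$. Each kick is $\rho(n_1R+n_0)$ for fixed integers $n_0,n_1$, plus the old kick if the port comes from $D$.
\item[(b)] Suppose $C$ embeds in $D$ with height $H\leq\rho/(2L)$ and clearance $m$, and with all counters staying in $[0,R]$. Then it has such an embedding in $D'$, with $L$ times the delay, height at most $33R^2\rho$, and clearance at least $\min\{\rho-LH,m\}$.
\end{itemize}
\end{lemma}

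\begin{proof}
A \emph{loop} is a switch with a wire from its out-port $1$ to its in-port $1$, with kicks $(-2,-2)$. Suppose a ray enters in-port $2$ with integer state $(y_0,2n)$, where $-5R\leq y_0<0$ and $4R\leq n\leq8R$. After $t$ rounds its state is
\[ (y_0+2t(n-t),\ 2n-4t). \]
The position is at least $1$ for $0<t<n$. Hence the ray leaves by out-port $2$ after exactly $n$ rounds, with state $(y_0,-2n)$.

Write $x$ for the last counter. Turn its tests into switches and keep all other nodes. Consider a wire of $D$ from $v$ to $v'$ which adds $\iota$ to $x$. Put $\tau=1$ if $v$ tests $x$ and $\tau=0$ otherwise, and define $\tau'$ likewise from $v'$. Let $q=2+\tau-\tau'$. Replace the wire by one wire, a loop, a chain of $q$ wires, a second loop, and one more wire. The first of these wires carries the increments of the other counters. We want the following states, for all $0\leq x\leq R$:
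\[
\begin{array}{ll}
\text{at }v:&(\tau(2x-1),\ 2x),\\
\text{entering the first loop:}&(2(\tau+1)x-5R,\ 2(4R+x)),\\
\text{entering the second loop:}&(2(\tau'-1)x-R,\ 2(8R-q-x)),\\
\text{at }v':&(\tau'(2x+2\iota-1),\ 2x+2\iota).
\end{array}
\]
The coefficients of $x$ in consecutive lines agree with free flight and with the reversal of slope in each loop. The constant terms can therefore be matched by kicks on the first wire, the last wire of the chain, and the final wire. These kicks have the form $n_1R+n_0$. The total length is
\[ 1+(4R+x)+q+(8R-q-x)+1=L. \]
The height is at most $32R^2$, and $|y|\geq1$ at all new switches. At a former test the sign of $2x-1$ gives the correct routing.

Multiply the new kicks by $\rho$ and add the old kicks at the old ports. As in Lemma~\ref{lem:lift}, a ray of $D$ of height $H$ gives a ray of $D'$, in which $(y,s,x)$ becomes
\[ (Ly+\rho\tau(2x-1),\ s+2\rho x). \]
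Its positions differ from $\rho$ times those listed above by at most $LH\leq\rho/2$. This gives the bounds in (b). Distinct rays remain distinct, because the number of rounds in the first loop determines $x$.
\end{proof}

Fix a finite alphabet. A \emph{diagram} is a circuit whose kicks are letters. The \emph{type} of one of its nodes consists of its kind and its four letters. Consider a family of diagrams whose nodes are named by binary strings, no name being used twice in the family. A Turing machine \emph{describes} the family if, given a string, it decides whether the string is a name, computes the type of that node, and finds the other end of the wire at any of its ports, or reports that the port is free. Our machines have one tape, the symbols $0$, $1$, and blank, and any finite number of states.

\begin{proposition}\label{prop:universal}
There is an absolute constant $c_1\in\NN$ with the following property. For each machine describing a family of diagrams, there are a number $R_0$ and a circuit $U$ with formal kicks. Each kick is an integer polynomial of degree at most $31$ in a variable $R$, possibly plus a letter.

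Let $G$ be a diagram in the family on whose names the machine uses at most $\beta$ tape cells, and let $R\geq\max\{R_0,2^{c_1\beta}\}$ be an integer. Then, for any real values of the letters, $G$ embeds in $U$ with delay at most $R^9$, clearance at least $1$, and height at most $R^{33}$.
\end{proposition}

\begin{proof}
\emph{Step 1: a counter program.}
We use Minsky's simulation \cite{Mi}. A one-tape machine is simulated by a finite deterministic program with three counters, whose instructions increment, decrement, or test one counter for zero, and jump. Two counters hold the halves of the tape in base $3$, and the third is used to multiply and divide by $3$. With $\beta$ tape cells the counters are bounded by $2^{O(\beta)}$, with an absolute constant.

We thus get a program with one \emph{terminal state} for each pair (type, port), behaving as follows. No instruction leads to a terminal state, and the instruction at a terminal state is a plain jump. Started there, the program checks that the counters are $(x_1,0,0)$, that $x_1$ encodes a node of the given type, and that the given port lies on a wire. If not, it never accepts. If so, it accepts with counters $(x_1',0,0)$, where $x_1'$ encodes the out-port at which that wire starts.

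Add a fourth counter which keeps the sum of all four constant. The program stops if this counter would become negative. Take the sum to be $\Sigma=2^{O(\beta)}$, large enough for all runs from nodes of $G$. Join each configuration to its successor. The component of an accepting configuration is a finite tree. The tree belonging to a wire of $G$ contains exactly two terminal configurations, one for each end of the wire, and both are leaves.

\smallskip
\emph{Step 2: reversibility.}
The \emph{pattern} of a counter vector is the set of its zero coordinates. A \emph{move} consists of a source state, a target state, a vector $\iota\in\{0,\pm1\}^k$, and two sets of patterns $Z,Z'$, such that adding $\iota$ maps the vectors with pattern in $Z$ bijectively to those with pattern in $Z'$. A finite system of moves is \emph{reversible} if moves with the same source have disjoint sets $Z$, and moves with the same target have disjoint sets $Z'$.

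Each edge in Step 1 transfers a unit between two counters, or leaves the counters unchanged, possibly under a zero test. Hence the kinds of edge-ends present at a configuration depend only on its state and pattern. Order them cyclically. The walk which leaves each vertex by the edge following the one on which it arrived is a reversible system. Indeed, take a state ``arriving'' and a state ``leaving'' for each kind of edge-end. Use one move to cross each kind of edge in each direction, and one move for each pattern to turn from an edge-end to the next. Omit the turns at terminal states.

In a finite tree this walk visits every leaf before returning to its start. So for each wire of $G$ it leads from the configuration of the out-port to that of the in-port. It takes $t=O(\Sigma^3)$ moves, with a constant depending on the program. For suitable $c_1$ and $R_0$ we have $R\geq\Sigma^4$ and $t\leq R$.

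\smallskip
\emph{Step 3: a common transition time.}
Add three counters $(x_5,x_6,x_7)$, initially $(R,0,0)$. Run the following stages on disjoint sets of states.
\begin{enumerate}
\item Perform the walk, transferring a unit from $x_5$ to $x_6$ at each move.
\item Transfer $x_5$ to $x_7$, using one move per unit.
\item Transfer $x_7$ back to $x_5$, using two moves per unit.
\item Run stage (1) backwards.
\item Perform the walk without touching the new counters.
\end{enumerate}
Stages (2) and (3) have separate states for each final state of the walk. Stage (2) is entered under the test $x_7=0$ and left under the test $x_5=0$. Stage (3) is left under the test $x_7=0$, and the second move of its cycle tests $x_5>0$. The whole system is therefore reversible. It has the same effect as the walk, and it restores the new counters. Counting the four moves between stages, it takes $3t+3(R-t)+4=3R+4$ moves.

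\smallskip
\emph{Step 4: a circuit with seven counters.}
Take one node of each type, with the letters of that type as kicks. All other kicks are zero. Take one wire for each move, carrying its increment. Give each port of the typed nodes a wire too, regarded as an extra move into the corresponding initial state or out of the corresponding final state.

At each state, let every incoming wire end in a binary tree of tests of depth $7$ which sorts rays by pattern. Let every outgoing wire begin at the root of the reverse of such a tree. For each pattern there is at most one incoming and at most one outgoing move. Wire the two corresponding leaves together.

Every run from Step 3 now gives a ray, and all these rays have length $14(3R+5)+1$. Started with state $(0,-a)$, such a ray has $y=0$ throughout, meets no intermediate switch, and ends with state $(0,b)$. So $G$ embeds with height $0$ and clearance $\infty$, and all counters stay in $[0,R]$.

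\smallskip
\emph{Step 5: removing the counters.}
Apply Lemma~\ref{lem:counter} seven times, with $\rho=1,R^5,\dots,R^{30}$. Its hypothesis holds each time because $(12R+2)\cdot33R^2\leq R^5/2$ for large $R$. The resulting circuit $U$ has kicks of the stated form. The embedding has delay $O(R^8)$, height at most $33R^{32}$, and clearance at least $1$. Increasing $R_0$ completes the proof.
\end{proof}

\section{A circuit with many copies of itself}\label{sec:self}

\begin{theorem}\label{thm:self}
For every $d\in\NN$ there are a closed circuit $U$ with kicks in $[-1,1]$, a number $\Delta>0$, and an embedding of $\Delta U$ in $U$ whose delay $\LL\geq2$, multiplicity $\MM$, height $H$, and clearance $m$ satisfy
\[ \MM\geq\LL^d,\qquad 20\LL\Delta\leq1,\qquad 2\LL\Delta H<m. \]
Moreover, $U$ has a wire from a switch to a switch, and a wire with zero kicks from out-port $1$ of a joint to in-port $1$ of the same joint.
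\end{theorem}

Two circularities have to be avoided. The machine which defines $U$ has to know $U$, so we give it the description of $U$ as part of its input. Also, the small kicks of $\Delta U$ have to be built from the kicks of $U$ in a short time. For this we take $\Delta$ to be a suitable algebraic integer.

Let $L,M,B,W$ be given by Proposition~\ref{prop:copies} for an exponent $d'$, and fix $\nu\in\NN$ with $2^\nu\geq4LB$. Let $I\geq\nu$ be an integer, and put $h=4I$. We choose $d'$ and $I$ below. For $J\in\NN$ set $Q=2^J$, and define $\xi\in(0,1/Q)$ and $\Delta$ by
\[ \xi^{2h+1}+Q\xi=1,\qquad \Delta=\xi^{2h}. \]
Then
\begin{equation}\label{eq:xi}
\Delta\cdot1=\xi^{2h},\qquad\Delta\xi^h=\xi^{3h},\qquad \Delta\xi^j=\xi^{j-1}-Q\xi^j\quad(h<j\leq3h).
\end{equation}

A \emph{monomial} is a symbol $Q^i\xi^j$ with $0\leq i\leq I$ and $h\leq j\leq3h$. Our \emph{letters} are the formal sums of monomials with coefficients in $\{0,\pm1,\pm2\}$. A \emph{scheme} $V$ is a closed circuit, with numbered nodes whose total is divisible by $W$, in which each kick is an integer polynomial in the symbol $Q$ of degree at most $I$, plus a letter. None of these formal objects depends on $J$. Evaluating the symbols gives a circuit $V_J$. In the rest of this section, implied constants are independent of $J$.

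Given $V$ and $J$, define
\[ G_0=\Delta V_J,\qquad G_l=S_{\rho_l}(G_{l-1}),\qquad \rho_l=2^{\nu(l-1)}\xi^h\qquad(1\leq l\leq J). \]
We write each kick of $G_J$ as an integer combination of monomials. For a kick of $G_0$ we use \eqref{eq:xi}, which gives coefficients $O(Q)$. For $\rho_l$ we write $2^{\nu(l-1)}=2^rQ^i$ with $0\leq r<J$ and $i\leq\nu$. By Proposition~\ref{prop:copies}(b), a kick of $G_J$ is obtained from a kick of $G_0$, or from a bounded integer multiple of some $\rho_l$, by at most $J$ multiplications by $0$, $\pm1$, or $\pm2$. So all coefficients are $O(Q^2)$. They are at most $Q^3$ in absolute value once $J$ exceeds a bound computable from $V$, which we assume from now on.

Next we spread the kicks out in time. For a kick $a=\sum_z n_zz$, where $z$ runs over the monomials, put
\[ a^{(t)}=\sum_{|n_z|\geq t}\operatorname{sgn}(n_z)\,z,\qquad\text{so that}\qquad a=\sum_{t=1}^{Q^3}a^{(t)}. \]
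Replace each wire of $G_J$, with kicks $a,b$, by a chain of $T_0=5Q^3$ wires, and number its joints $1,\dots,T_0-1$. For $1\leq t\leq Q^3$, put the kicks $2a^{(t)}$ and $2b^{(t)}$ on the in-ports of joints $t$ and $T_0-t$. Put $-a^{(t)}$ and $-b^{(t)}$ on the out-ports of joints $2t$ and $T_0-2t$. All other kicks are zero. The result is a diagram $G(V,J)$.

The kicks on a chain have the same sum and first moment as a kick $a$ at time $0$ and a kick $b$ at time $T_0$. Hence $G_J$ embeds in $G(V,J)$, with all $\sigma_v=0$, with delay $T_0$, clearance $\infty$, and height $O(Q^{I+6}\xi^h)$.

\begin{lemma}\label{lem:space}
There is an absolute constant $c_2\in\NN$ such that, for any choice of $d'$ and $I$, the family of all diagrams $G(V,J)$ is described by a machine which uses at most $c_2J$ cells on the names of $G(V,J)$, provided $J$ is large enough in terms of $V$, $d'$, and $I$.
\end{lemma}

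\begin{proof}
A name consists of $V$, $J$, and either a node of $G_J$, or an out-port of $G_J$ together with a position on its chain. It has at most $(\log_2c_0+4)J+O(1)$ bits. The table of Proposition~\ref{prop:copies}(b) is stored in the states of the machine and takes no tape.

To find the other end of a wire of $G_J$, apply Proposition~\ref{prop:copies}(b) recursively, overwriting the current port and keeping one bit per level. At level $0$, consult $V$. To find the kind of a node or the kick at a port, descend through the levels in the same way, keeping the product of the multipliers. The coefficients of the monomials are computed one at a time, and each has at most $3J+O(1)$ bits. Comparing them with the position on the chain gives the letters, which are accumulated in the state of the machine.

The number of registers used is an absolute constant. Each has length at most an absolute multiple of $J$, plus $O(1)$.
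\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:self}]
Put $c=c_1c_2$, which is absolute. Choose $d'=(9c+5)d$ and $I=\max\{\nu,31c\}$. Apply Proposition~\ref{prop:universal} to the machine of Lemma~\ref{lem:space}, and substitute $R=Q^c$ in the resulting circuit. The loops of Lemma~\ref{lem:counter} provide a wire from a switch to a switch. Add a joint with the other wire required in the theorem. Add idle joints to make the number of nodes divisible by $W$, and match the free ports by wires with zero kicks. We obtain a scheme $V$, which does not depend on $J$.

Now let $J$ be large, and put $U=V_J$. Recall that $\xi^h<Q^{-4I}$ and $R^{31}\leq Q^I$. The kicks of $G_0=\Delta U$ are $O(Q^I\xi^{2h})$, so they are smaller than $\rho_1=\xi^h$. Since $B\rho_l\leq\rho_{l+1}$, Proposition~\ref{prop:copies}(a) applies at every level.

We claim that $G_0$ embeds in $G_l$ with delay $L^l$, multiplicity $M^l$, height at most $2B\rho_l$, and clearance at least $\xi^h$. This follows by induction from Lemma~\ref{lem:lift}(b), because $L\cdot2B\rho_l\leq\rho_{l+1}/2$. For $l=J$ the height is at most $Q^\nu\xi^h$. Composing with the embedding of $G_J$ in $G(V,J)$ gives height $O(Q^{I+6}\xi^h)$ and clearance at least $\xi^h$.

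By Proposition~\ref{prop:universal}, $G(V,J)$ embeds in $U$ with delay at most $R^9$ and clearance at least $1$. Since $R^9Q^{I+6}\xi^h\to0$ as $J\to\infty$, we may compose once more. We obtain an embedding of $\Delta U$ in $U$ with
\[ \MM=M^J,\qquad \LL\leq5Q^3R^9L^J,\qquad H\leq2R^{33},\qquad m\geq\xi^h. \]
As $L\geq2$, we have $\LL\leq L^{(9c+5)J}$, and so $\MM\geq\LL^d$. As $L^J\leq Q^I$ and $R^{42}\leq Q^{2I}$,
\[ \LL R^{33}\Delta/\xi^h=O(Q^{3I+3}\xi^h)\longrightarrow0. \]
This gives the other two inequalities for large $J$. Finally, multiplying $U$ by a small constant brings its kicks into $[-1,1]$, and it multiplies $H$ and $m$ by the same factor.
\end{proof}

\section{From circuits to polygons}\label{sec:polygon}

Fix $U$ and the embedding given by Theorem~\ref{thm:self}. Write $a_e^*,b_e^*$ for the kicks of a wire $e$, and put $r_e=a_e^*+b_e^*$.

\subsection{Euclidean circuits and renormalization}

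For a parameter $x=(\eps,(\ell_e,a_e)_e)$, let $U(x)$ have the same nodes, wires, and routing rules as $U$, but let $e$ act by
\begin{equation}\label{eq:euclid}
(y,s)\longmapsto\Bigl(y+\ell_e\,\frac{\sin(\eps(s+a_e))}{\eps},\ s+r_e\Bigr).
\end{equation}
This is analytic in $x$, and it reduces to \eqref{eq:wire} at $x_*=(0,(1,a_e^*)_e)$. We give the parameter space the maximum norm.

For $\eps>0$, regard $\eps s$ as the angle of an oriented line in the plane and $\eps y$ as its signed distance from the origin. Then \eqref{eq:euclid} is the exact change of coordinates under a Euclidean motion, composed of a rotation, a translation by $\ell_e$, and another rotation.

Fix one of the copies, with index $u\in\{1,\dots,\MM\}$. Let it assign the path $e_1\cdots e_\LL$ to a wire $e$ from $v$ to $v'$. Put
\[ \alpha_j=r_{e_1}+\dots+r_{e_{j-1}}+a_{e_j},\qquad Z=\sum_{j=1}^{\LL}\ell_{e_j}\exp(\mathrm i\eps\alpha_j). \]
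Define $F_u(x)=(\eps',(\ell_e',a_e')_e)$ by
\[ \eps'=\Delta\eps,\qquad \ell_e'=\frac{|Z|}{\LL},\qquad a_e'=\frac1\Delta\Bigl(\frac{\arg Z}{\eps}+\sigma_v\Bigr). \]
The functions $\ell_e'$ and $a_e'$ are analytic near $x_*$ and even in $\eps$. Let
\[ \KK=\{(y,s):|y|\leq2H,\ |s|\leq3H+2\}. \]

\begin{lemma}\label{lem:renorm}
There is a ball about $x_*$ on which the following hold for every $u$.
\begin{itemize}
\item[(a)] $F_u(x_*)=x_*$ and $|F_u(x)-x_*|\leq\Delta^{-2}|x-x_*|$.
\item[(b)] Every ray of $U(F_u(x))$ with states in $\KK$ lifts to a ray of $U(x)$ with states in $\KK$. Each wire is replaced by its path in the $u$th copy, and $(y,s)$ at $v$ becomes $(\LL\Delta y,\sigma_v+\Delta s)$ at $\varphi(v)$.
\end{itemize}
\end{lemma}

\begin{proof}
In $U(x)$ the path $e_1\cdots e_\LL$ adds
\[ \frac1\eps\sum_j\ell_{e_j}\sin(\eps(s+\alpha_j))=\frac{|Z|}{\eps}\sin(\eps s+\arg Z) \]
to the position. It adds $\sum_jr_{e_j}$ to the slope, and this sum equals $\Delta r_e+\sigma_{v'}-\sigma_v$ by Definition~\ref{def:copy}. Hence the change of coordinates in (b) turns the action of this path exactly into the action of $e$ in $U(F_u(x))$. At $x_*$ the path takes $(0,\sigma_v-\Delta a_e^*)$ to position $0$. It follows that $F_u(x_*)=x_*$.

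At $\eps=0$ we have $|Z|=\sum_j\ell_{e_j}$ and $(\arg Z)/\eps=\sum_j\ell_{e_j}\alpha_j/\sum_j\ell_{e_j}$. Since $|\alpha_j|\leq2\LL$ at $x_*$, we get
\[ \|DF_u(x_*)\|\leq(4\LL+1)/\Delta<\Delta^{-2}. \]
This proves (a).

For (b) it suffices to treat rays of length one, because the change of coordinates preserves the sign of $y$. At $x=x_*$, Lemma~\ref{lem:lift}(a) applies since $2\LL\Delta H<m$. The lift has height at most $H+2\LL\Delta H\leq1.1H$. By \eqref{eq:wire} its slopes are at most $2.2H+1$ in absolute value. So its states are interior to $\KK$, and the sign conditions at its intermediate switches are strict. By compactness of $\KK$, both properties persist for all $x$ near $x_*$.
\end{proof}

The maps $F_u$ differ from each other away from $x_*$. We only need to tune the parameter for one of them, which we do by the Lyapunov--Perron method.

\begin{lemma}\label{lem:stable}
For every sufficiently small $\eta>0$ there is a parameter $x_0$ with $\eps=\eta$ such that $|F_1^j(x_0)-x_*|\leq\eta\Delta^{j/2}$ for all $j\geq0$.
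\end{lemma}

\begin{proof}
In coordinates centered at $x_*$ we have $F_1(\eps,p)=(\Delta\eps,\,Ap+g(\eps,p))$, where $A$ is linear. Here $g(0)=0$, and $Dg(0)=0$ by evenness in $\eps$. Choose $\theta\in(\Delta,\Delta^{1/2})$ which is not the modulus of an eigenvalue of $A$. Let $\Pi_-$ and $\Pi_+$ be the spectral projections for the eigenvalues of modulus below and above $\theta$.

On sequences with norm $\sup_{j\geq0}\theta^{-j}|p_j|$, the operator
\[ (\Gamma f)_j=\sum_{i<j}A^{j-1-i}\Pi_-f_i-\sum_{i\geq j}A^{j-1-i}\Pi_+f_i \]
is bounded, and it satisfies $(\Gamma f)_{j+1}-A(\Gamma f)_j=f_j$. For small $\eta$, the map
\[ (p_j)_j\longmapsto\Gamma\bigl((g(\Delta^j\eta,p_j))_j\bigr) \]
is a contraction of the closed ball of radius $\eta$. Its fixed point gives an orbit $(\Delta^j\eta,p_j)$ of $F_1$ with the required bound.
\end{proof}

\subsection{Realization by mirrors}

\begin{proposition}\label{prop:polygon}
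For every $x$ with $\eps>0$ sufficiently close to $x_*$ there is a simple polygon $\Omega_x$ with the following property. Every ray of $U(x)$ of length $n$ with states in $\KK$ determines a billiard trajectory in $\Omega_x$ of length at most $2n$, with $O(n)$ reflections, whose sequence of sides determines the path of the ray. A ray which starts and ends at switches with $y=0$ gives a generalized diagonal. A ray which closes up at a joint gives a periodic trajectory.
\end{proposition}

\begin{proof}
We view billiard trajectories as geodesics on the oriented double of the polygon. Each node will be a point of the unit circle, and each of its ports will be a direction at that point in the double.

\smallskip
\emph{Nodes.} At a switch, place a corner of angle $2\pi/3$ bisected by the radius. In the double it is a cone point of angle $4\pi/3$. Measure directions modulo $4\pi/3$ from a side, and let $\phi=\pi/12$. Take $\phi$ and $\phi+2\pi$ as the in-ports and $\phi\pm\pi$ as the out-ports. These project to four distinct directions inside the corner.

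A geodesic which comes in parallel to a direction $\psi$ goes out parallel to $\psi+\pi$ or $\psi-\pi$, according to the side on which it passes the cone point. Since $4\pi\equiv0$, the out-ports can be numbered so that this is exactly the rule for a switch. The angle relative to the port and the signed distance from the cone point are preserved.

At a joint, place a short mirror tangent to the circle. Its ports are given by two distinct straight lines through the point in the double, oblique to the mirror and with distinct projections. With the nodes in general position, the chords in the directions of the ports end at points of the circle which are distinct from each other and from the nodes.

\smallskip
\emph{Wires.} For each wire, join the endpoints of the chords of its two ports by a polygonal path through five or six further points of the circle. At each bend place a short mirror perpendicular to the bisector. Choose between five and six so that the path arrives in the correct half of the double.

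As the free points vary, the total length from node to node takes every value in $[6,8]$. The configurations of distinct points at which no partial derivative of the length vanishes are open and dense. Their lengths therefore contain an open dense subset of $[6,8]$. Choose a length available for all wires. By moving along the level sets, arrange that all marked points on the circle are distinct. Rescale so that the common length is $1$.

\smallskip
\emph{The polygon.} Add an auxiliary point of the circle between any two consecutive marked points, and take the convex hull of all the points. Each marked point has a small disc around it which meets only the chords ending there. Inside this disc, replace the boundary by a polygonal arc which contains the prescribed mirror or corner, flanked by auxiliary sides, and which does not cross these chords. This gives a simple polygon. In its double each wire is a geodesic of length $1$, and it has mirrors which no other wire uses.

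\smallskip
\emph{Perturbation.} Unfolding along a wire gives a Euclidean motion between the frames of its two ports. At present it is translation by $1$. Tilting a mirror about one of its points composes this motion with a rotation about the unfolded point. Two consecutive mirrors unfold to distinct lines, and infinitesimal rotations about three noncollinear points span the Lie algebra of Euclidean motions. By the implicit function theorem, small movements of two mirrors of the wire realize every nearby motion.

As $x\to x_*$, the motions in \eqref{eq:euclid} tend to translation by $1$. We realize them independently for all wires and call the resulting polygon $\Omega_x$. A state in $\KK$ represents a line at distance and angle $O(\eps)$ from the reference geodesic. For $x$ close to $x_*$ it hits the same mirrors, and it can approach a vertex only at a switch. There it follows the rule described above, and it hits the vertex exactly when $y=0$. The assertions follow.
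\end{proof}

\section{Counting orbits}\label{sec:count}

\begin{proof}[Proof of Theorem~\ref{thm:A}]
We may assume $d\in\NN$. Apply Theorem~\ref{thm:self} with exponent $5(d+2)$. Take $\eta<1$ small enough for Lemmas~\ref{lem:renorm} and \ref{lem:stable} and Proposition~\ref{prop:polygon}. Let $x_0$ be given by Lemma~\ref{lem:stable}, and set $\Omega=\Omega_{x_0}$.

Fix $k\geq1$ and any word $(u_1,\dots,u_k)\in\{1,\dots,\MM\}^k$. Starting from $x_0$, apply $F_1$ exactly $4k$ times, and then apply $F_{u_1},\dots,F_{u_k}$. Call the resulting parameters $x_0,\dots,x_{5k}$. By Lemmas~\ref{lem:stable} and \ref{lem:renorm}(a),
\[ |x_{4k+j}-x_*|\leq\eta\,\Delta^{2k-2j}\leq\eta\qquad(0\leq j\leq k). \]
So Lemma~\ref{lem:renorm}(b) applies at all $5k$ steps.

In $U(x_{5k})$ each wire $e$ carries the ray from $(0,-a_e)$ to $(0,r_e-a_e)$, and both states lie in $\KK$. Lifting this ray $5k$ times gives a ray of $U(x_0)$ of length $n_k=\LL^{5k}$, with states in $\KK$. For fixed $e$, different words give different paths. Indeed, the paths of the embedding are distinct and have a common length, so the substitutions can be undone one at a time. We obtain
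\[ \MM^k\geq n_k^{\,d+2} \]
distinct paths.

First let $e$ run from a switch to a switch. The lifts start and end at switches with $y=0$, so they give distinct oriented generalized diagonals. Hence $N_\Omega(2n_k)\geq\frac12n_k^{d+2}$.

Next let $e$ be the loop at a joint provided by Theorem~\ref{thm:self}. Since $r_e=0$, its ray closes up, and so do the lifts. They give periodic trajectories. Trajectories in one parallel family have the same cyclic sequence of sides, so at most $2n_k$ of our paths belong to any one family. Hence $P_\Omega(2n_k)\geq\frac12n_k^{d+1}$. The first $O(n_k)$ reflections of these trajectories determine their paths, so $p_\Omega(Cn_k)\geq n_k^{d+2}$ for some integer $C$ independent of $k$.

The three counting functions are nondecreasing, and $n_{k+1}/n_k$ is constant. Each function is therefore eventually bounded below by a positive multiple of the $(d+1)$st power of its argument. All the trajectories we counted have $O(n_k)$ reflections, which gives the last assertion.
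\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:B}]
Let $\Omega$ be given by Theorem~\ref{thm:A} with exponent $d+1$. Its double is a flat sphere with cone points. Take a large prime $q$, and assign to the cone points nonzero residues modulo $q$ with sum zero. The associated cyclic branched cover multiplies every cone angle by $q$. For large $q$ all these angles exceed $2\pi$, and the genus is at least $2$ by the Gauss--Bonnet formula.

Generalized diagonals lift to saddle connections of the same length. Periodic families lift to cylinders at most $2q$ times as long. Distinct objects have distinct lifts, so both counts eventually exceed $T^d$.
\end{proof}

\begin{thebibliography}{CCESW}

\bibitem[Be]{Be} C. H. Bennett, \emph{Logical reversibility of computation}, IBM J. Res. Develop. 17 (1973), 525--532.

\bibitem[CCESW]{CCESW} B. Call, D. Constantine, A. Erchenko, N. Sawyer, and G. Work, \emph{Unique equilibrium states for geodesic flows on flat surfaces with singularities}, arXiv:2101.11806.

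\bibitem[CP]{CP} G. Casati and T. Prosen, \emph{Triangle map: a model of quantum chaos}, Phys. Rev. Lett. 85 (2000), 4261--4264.

\bibitem[CHT]{CHT} J. Cassaigne, P. Hubert, and S. Troubetzkoy, \emph{Complexity and growth for polygonal billiards}, Ann. Inst. Fourier 52 (2002), 835--847.

\bibitem[DRS]{DRS} B. Durand, A. Romashchenko, and A. Shen, \emph{Fixed-point tile sets and their applications}, J. Comput. System Sci. 78 (2012), 731--764.

\bibitem[Ga]{Ga} P. G\'acs, \emph{Reliable cellular automata with self-organization}, J. Statist. Phys. 103 (2001), 45--267.

\bibitem[Gu]{Gu} E. Gutkin, \emph{Billiard dynamics: an updated survey with the emphasis on open problems}, arXiv:1301.2547.

\bibitem[Ho]{Ho} W. P. Hooper, \emph{Lower bounds on growth rates of periodic billiard trajectories in some irrational polygons}, J. Mod. Dyn. 1 (2007), 649--663.

\bibitem[Ka87]{Ka87} A. Katok, \emph{The growth rate for the number of singular and periodic orbits for a polygonal billiard}, Comm. Math. Phys. 111 (1987), 151--160.

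\bibitem[Ka]{Ka5} A. Katok, \emph{Five most resistant problems in dynamics}, problem list.

\bibitem[KNT]{KNT} T. Krueger, A. Nogueira, and S. Troubetzkoy, \emph{On the complexity of polygonal billiards}, arXiv:2312.04133.

\bibitem[LMT]{LMT} K.-J. Lange, P. McKenzie, and A. Tapp, \emph{Reversible space equals deterministic space}, J. Comput. System Sci. 60 (2000), 354--367.

\bibitem[Ma88]{Ma88} H. Masur, \emph{Lower bounds for the number of saddle connections and closed trajectories of a quadratic differential}, in Holomorphic Functions and Moduli, Vol. I, Springer, 1988, 215--228.

\bibitem[Ma90]{Ma90} H. Masur, \emph{The growth rate of trajectories of a quadratic differential}, Ergodic Theory Dynam. Systems 10 (1990), 151--176.

\bibitem[Mi]{Mi} M. Minsky, \emph{Computation: Finite and Infinite Machines}, Prentice-Hall, 1967.

\bibitem[RTY]{RTY} J. H. Reif, J. D. Tygar, and A. Yoshida, \emph{Computability and complexity of ray tracing}, Discrete Comput. Geom. 11 (1994), 265--287.

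\bibitem[Sc]{Sc} D. Scheglov, \emph{Complexity growth of a typical triangular billiard is weakly exponential}, arXiv:1208.4679.

\bibitem[Si]{Si} M. Sipser, \emph{Halting space-bounded computations}, Theoret. Comput. Sci. 10 (1980), 335--338.

\bibitem[Tr]{Tr} S. Troubetzkoy, \emph{Complexity lower bounds for polygonal billiards}, Chaos 8 (1998), 242--244.

\end{thebibliography}

\end{document}
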